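# Map graphs and k-map graphs can be recognized in quadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that map graphs can be recognized in $O(n^2)$ time, and $k$-map graphs in $k^{O(1)}n^2$ time. No polynomial-time algorithm was known for any fixed $k\ge5$. For unrestricted map graphs, the only polynomial-time algorithm was announced by Thorup in 1998, with an exponent estimated at 120 and without a complete proof. Our main tool is a gluing theorem for two maps that overlap in an annulus of constant width.

## 1. Introduction

A *map* is a finite family of closed discs in the sphere with disjoint interiors, called *nations*. Its *map graph* has the nations as vertices, two being adjacent if they share at least one point. If at most $k$ nations meet at any point, the graph is a *$k$-map graph*. We write $k=\infty$ when there is no restriction. Chen, Grigni and Papadimitriou [5] introduced these classes. The 3-map graphs are the planar graphs.

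The best known recognition results are as follows.

- Brandenburg [3] recognizes optimal 1-planar graphs, which are the 4-map graphs with $4n-8$ edges, in linear time. Förster, Kaufmann and Raftopoulou [8] do the same for simple optimal 2-planar graphs, which are the 5-map graphs with $5n-10$ edges. They ask about general 5-map graphs.
- Cubic-time algorithms are known for hole-free 4-map graphs, whose nations cover the sphere [6], and for all 4-map graphs [4].
- For every fixed $k\ge5$, polynomial-time recognition has been open. Angelini et al. [1] solve the problem on graphs of bounded treewidth.
- For $k=\infty$, Thorup [14] announced a polynomial-time algorithm, whose exponent is estimated at about 120 [6]. His extended abstract does not contain a complete proof, and the algorithm neither returns a map nor handles finite $k$ (see [1]). Finding a faster algorithm is a long-standing problem [1, 7].

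We settle the last two problems.

**Theorem 1.** *There are deterministic algorithms that, given an $n$-vertex graph $G$, decide*

1. *in $O(n^2)$ time whether $G$ is a map graph;*
2. *in $k^{O(1)}n^2$ time whether $G$ is a $k$-map graph, where $k\ge3$ is part of the input.*

*If the answer is yes, a corresponding map can be constructed in polynomial time. In particular, the least $k\ge3$ for which $G$ is a $k$-map graph can be computed in polynomial time.*

The algorithm adds one vertex at a time, as in iterative compression [10], and deletes irrelevant vertices, following Robertson and Seymour [12]. The difficulty is to prove that irrelevant vertices exist. Two maps of the same graph can realize its cliques differently, and these choices can constrain one another. Section 3 shows that two maps can nevertheless be modified to agree along a suitable cycle. Section 4 derives the algorithm.

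The constants in Theorem 1 are very large. We do not treat the hole-free variant.

## 2. Witnesses

We write $N[\cdot]$ for closed neighbourhoods and $N^r[w]$ for the ball of radius $r$ around $w$.

A *$k$-witness* of $G$ is a family $W$ of cliques of size at most $k$, called *points*, such that every edge lies in a point and the vertex–point incidence graph is planar. For $3\le k\le\infty$, a graph is a $k$-map graph if and only if it has a $k$-witness, and a witness is easily converted into a map [5]. Witnesses restrict to induced subgraphs. By Euler's formula, a witness whose points are distinct and have size at least two has size $O(n)$.

We identify $W$ with its incidence graph, drawn in the sphere, and call the vertices of $G$ nations. A *lift* of a walk in $G$ is obtained by choosing a point for each of its edges. For a set $Y$ of nations, $Y^+$ consists of $Y$ and all points meeting $Y$. Two pairs $a,b$ and $x,y$ *alternate* at a point if they occur around it in the order $a,x,b,y$.

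We use five facts. The first four are elementary.

**(W1)** If two nations lie on opposite sides of a cycle of $W$, then every point containing both lies on the cycle.

**(W2)** Let $a,b$ lie in a point $p$, and let $w\notin p$ be adjacent to both. Choose points $r\supseteq\{b,w\}$ and $r'\supseteq\{a,w\}$. We call $a\,p\,b\,r\,w\,r'$, or $a\,p\,b\,r$ if $r=r'$, an *$(a,p,b,w)$-cycle*. Each of its points contains $a$ or $b$, and each except $p$ contains $w$. It separates any two nations that alternate with $a,b$ at $p$.

**(W3)** Assign each edge of $G$ to a point containing it. Thicken the star of each point to a disc, and draw the assigned edges as chords. In this *standard drawing*, two edges cross only if their ends are four distinct nations of one point.

**(W4)** Let $Y$ be a connected induced subgraph of a plane graph, with neighbourhood $T$. Contract $Y$ to the centre of a star with leaves $T$. This star can be replaced by any graph drawn in a disc with $T$ on the boundary in the same cyclic order, without changing the rest of the drawing. If a cycle through $T$ avoids $Y$, the required order is the order on that cycle.

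**(W5)** For every clique $K$ there are at most four *special* nations and at most three points such that any two non-special nations of $K$ share one of these points. This follows from the classification of cliques in [5]: either one point contains all but at most one nation of $K$, or three points cover all pairs of $K$, or $|K|=4$.

## 3. The gluing theorem

**Theorem 2.** *Let $G$ be a connected graph whose vertex set is partitioned into $I,A,O$. Let $B_I,B_O\subseteq A$ be nonempty connected sets with $N(I)\subseteq B_I$ and $N(O)\subseteq B_O$. Let $W_1$ be a $k$-witness of $G-I$, and $W_2$ a $k$-witness of $G-O$. Suppose that $G[A]$ has a cycle $C_0$ such that*

*(a) some lift of $C_0$ in $W_2$ is a cycle separating $B_I$ from $B_O$;*

*(b) for each $w$ at distance at most 3 from $C_0$, the ball $N^4[w]$ misses $B_I\cup B_O$ and misses some $B_I$–$B_O$ path $P_w$ of $G[A]$.*

*Then $G$ has a $k$-witness, which can be computed from these data in polynomial time.*

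### 3.1 Conventions

Call the vertices $w$ in (b) *central*, and put $R=N[C_0]$. The balls in (b) lie in $A$. Fix a vertex $\infty\in B_O$. The *outside* of a simple closed curve avoiding $\infty$ is the side containing $\infty$.

A cycle is *short* if its nations lie in $N^2[w]$ for some central $w$. The connected set $I\cup B_I\cup P_w\cup B_O\cup O$ then lies outside it. Here and below, a set of nations considered in $W_i$ is restricted to the nations of $W_i$. Paths between vertices of $A$ are always chosen in $G[A]$, by rerouting through $B_I$ and $B_O$, so they lift to both witnesses.

For central $w$, let $D_w$ be the component of $G-N[w]$ containing $\infty$, and put
$$S_w=N(D_w)\subseteq N(w),\qquad X_w=V(G)\setminus(D_w\cup S_w).$$
For central $t$ and $x$, say that $t$ *dominates* $x$ if $x\in X_t$, or equivalently if $D_t\subseteq D_x$. If $t$ does not dominate $x$, there is an induced path from $x$ to $\infty$ whose vertices other than $x$ avoid $N[t]$. We call it a *$t$-escape* of $x$.

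Distinct central vertices $t,x$ with $D_t=D_x$ are *twins*. A twin of $x$ lies in $X_x$ and is adjacent to all of $S_x$.

A vertex $x\in R$ is *strong* if

1. every other vertex of $N^2[x]$ that dominates $x$ is a twin of $x$, and
2. the complement of $G[S_x]$ is connected.

### 3.2 A property shared by both witnesses

**Lemma 3.** *Let $x$ be strong, and let $a,b,c$ be distinct vertices, none of which dominates $x$. If a point of one witness contains $x,a,b,c$, then $x$ is not inside any cycle of the other witness whose nations lie in $\{a,b,c\}$.*

*Proof.* Suppose that $p$ is such a point of $W$ and $\Delta$ is such a cycle of $W'$. Name the vertices so that their order at $p$ is $x,a,b,c$.

For $t\in\{a,b,c\}$, take a $t$-escape $\pi_t$ of $x$, and let $t'$ be its first vertex outside $\Delta$. By (W1), $t'$ lies in a point $q_t$ of $\Delta$, and $t\notin q_t$. Hence $\Delta$ is a hexagon, and $q_t$ is its point opposite $t$. The vertex $t'$ lies in no other point of $\Delta$.

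Let $\beta\in q_b$ be any nation outside $\Delta$ that is not adjacent to $b$; for example, $\beta=b'$. In $W$ choose points $r\supseteq\{c,\beta\}$ and $r'\supseteq\{a,\beta\}$. The resulting $(a,p,c,\beta)$-cycle $\Delta_\beta$ separates $x$ from $b$.

Follow $\pi_a$ from $x$ to $a'$, and then take the edge $a'b$. This path avoids $a,c,\beta$, so one of its edges crosses $\Delta_\beta$ at a point. Every edge of the path has an end outside $N[a]$. So that point is $r$, and $a\notin r$; in particular $r\ne r'$.

Both ends of the crossing edge are adjacent to $\beta$. But $b$ is not adjacent to $\beta$. Neither is any vertex of $\pi_a$ strictly between $x$ and $a'$, since such a vertex is inside $\Delta$ and not in $q_b$. Thus the crossing edge is $xa'$, and $x,a'\in r$. Symmetrically, $x,c'\in r'$.

In particular $x$ is adjacent to $a',b',c'$. Escapes are induced, so $a',b',c'\in S_x$. By (W1), every point of $\Delta$ contains $x$, and we have seen the same for $\Delta_\beta$. Hence $D_x$ is outside both cycles, and neither cycle has a vertex of $S_x$ inside. It follows that $a'$ is outside $\Delta_\beta$ and $x$ is inside. It also follows that every vertex of $S_x\setminus N[b]$ is a valid choice of $\beta$.

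We claim that $S_x\setminus N[b]=\{b'\}$. Suppose that $\beta\neq b'$ is another member, and let $r,r'$ be the points chosen for $b'$. The cycle $\Delta_\beta$ separates $x$ from $a'$ and from $c'$, so it passes through $r$ and $r'$. Hence both points contain $\beta$. Let $Y$ consist of $D_x^+$, $a'$, a point containing $a'b$, $b$ and $p$. Then $Y$ is connected, and $\{r,r',Y\}$ and $\{x,b',\beta\}$ form a $K_{3,3}$ minor of $W$. This proves the claim.

Now $x,a,b',c$ occur in this order at $q_b$, and $x$ is inside $\Delta_{b'}$. The vertex $b'\in S_x$ is not a twin of $x$, so it does not dominate $x$. We can therefore repeat the argument with $b'$ in place of $b$ and the witnesses exchanged. This gives $S_x\setminus N[b']=\{b''\}$. Repeating it once more gives $S_x\setminus N[b'']=\{b'\}$.

So $\{b',b''\}$ is a component of the complement of $G[S_x]$. It does not contain $a'$, which is adjacent to $b'$. This contradicts the assumption that $x$ is strong. ∎

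### 3.3 A cycle of strong vertices

Call a cycle of $G[R]$ *essential* if a generic curve from $B_I$ to $B_O$ crosses its lift in $W_2$ an odd number of times. This parity is additive over sums of cycles and vanishes on short cycles. In particular it does not depend on the lift. The cycle $C_0$ is essential.

The lift of an essential cycle meets the lift of $P_w$. Consequently:

> **(†)** If $C$ is essential and $w$ is central, some vertex of $C$ is joined to $\infty$ by a path avoiding $N^3[w]$.

**Lemma 4.** *Suppose that a short cycle $Q$ of $G$ does not cross itself in a standard drawing and has a vertex of $R$ inside. Then some edge of $Q$ has both ends in $R$.*

*Proof.* By (†), $C_0$ has a vertex outside $Q$. So there is a path from the inside of $Q$ to the outside whose vertices, except possibly the first, lie on $C_0$. It passes through a vertex of $Q$ or crosses an edge of $Q$. Either case gives the required edge. ∎

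**Lemma 5.** *A shortest essential cycle $C$ is induced, has length at least six, and has the following properties.*

1. *For $w\in R$, the set $N[w]\cap C$ lies within three consecutive vertices of $C$.*
2. *There are no adjacent $w,w'\in R\setminus C$ and consecutive $v_1,\dots,v_5\in C$ with $w$ adjacent to $v_1,v_2$ and $w'$ adjacent to $v_4,v_5$.*
3. *For $u\in C$ we have $C\setminus N[u]\subseteq D_u$. If $w\in R$ dominates $u$, then $w$ is adjacent to both neighbours of $u$ on $C$.*

*Proof.* A chord would split $C$ into two shorter cycles, one of them essential. A cycle of length at most five is short.

For (1), we may assume that $w\notin C$ has at least two neighbours on $C$. These divide $C$ into arcs, one of which forms an essential cycle with $w$. That arc has length at least $|C|-2$.

In (2), the path $v_1ww'v_5$ would give a shorter cycle that differs from $C$ by a cycle in $N^2[v_3]$, and is therefore essential.

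For (3), take $w\in R$ and remove from $C$ a shortest arc containing $N[w]\cap C$. By (1) and (†), the rest lies in $D_w$. So a vertex of $C\cap X_w$ must be the middle vertex of a removed arc with three vertices. ∎

**Lemma 6.** *Some shortest essential cycle consists of strong vertices.*

*Proof.* Let $C$ be a shortest essential cycle, and let $u\in C$ have neighbours $x,y$ on $C$. Put $Z=N(x)\cap N(y)$. Replacing $u$ by any vertex of $Z\cap R$ gives a shortest essential cycle. It therefore suffices to find a strong vertex in $Z\cap R$.

Fix a standard drawing obtained from $W_2$. Since $x$ and $y$ are nonadjacent, the paths $xzy$ with $z\in Z$ form a plane graph. Its outer face is incident with some $z\in Z\cap R$: take $u$ if possible, and otherwise apply Lemma 4 to the outer 4-cycle.

Starting from $z$, repeatedly move from the current vertex $w$ to a vertex $t\in N^2[w]$ with $D_t\subsetneq D_w$. We stay in $R$. Indeed, if $t\notin R$, then $C_0\subseteq D_t$ by (†), so $t$ dominates no vertex of $R$.

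The final vertex $w$ satisfies the first condition for being strong and dominates $z$. Lemma 5(3), applied to the cycles through $z$ and through $w$, gives $w\in Z$ and $x,y\in S_w$.

Suppose that the complement of $G[S_w]$ is disconnected. One component contains both $x$ and $y$; consider another. If it is a single vertex $t$, then $S_w\subseteq N[t]$, so $t$ dominates $w$ without being its twin. This is impossible. So it contains two nonadjacent vertices $t,t'$, both in $Z$. The wheel with hub $w$ and rim $xtyt'$ contains no 4-clique of $G$, so it is drawn without crossings.

Suppose that $\infty$ lies in a triangular face of the wheel, say $wxt$. Take a path from $y$ to $\infty$ in $D_x$, and let $s$ be its last vertex in $N[w]$. Then $s\in S_w\setminus N[x]$, so $s$ is adjacent to $t'$. The path from $s$ to $\infty$ cannot meet or cross the triangle, so $s$ lies in the face $wxt$. The edge $st'$ therefore crosses the triangle. By (W3), either $s$ is adjacent to $x$ or $t'$ is adjacent to $t$, a contradiction.

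So $\infty$ lies in the face bounded by the rim. Since $z\in X_w$, we have $z\ne t,t'$. By its choice, $z$ lies in this face too. Hence the cycle $xwyz$ separates $t$ from $t'$. But a path from $t$ to $t'$ through $D_w$ cannot meet or cross this cycle, because $w$ and $z$ have no neighbours in $D_w$. Thus $w$ is strong. ∎

Fix such a cycle $C$. An edge of $C$ is *matched* if some set containing it is a point of both witnesses. We now modify the witnesses until all edges of $C$ are matched. A modification *fixes* a set $D$ if it keeps all points meeting $D$, with their incidences and their drawing.

### 3.4 Vertices with twins

**Lemma 7.** *If $u\in C$ has a twin $u'$, the two $k$-witnesses can be modified, fixing $D_u$, so that both edges of $C$ at $u$ are matched.*

*Proof.* Write $D,S,X$ for $D_u,S_u,X_u$. The two neighbours of $u$ on $C$ lie in $S$ and are nonadjacent.

Suppose that $|S|=2$. The subgraph $X^+\cup S$ of $W_1$ has both vertices of $S$ on the face containing $D^+$. Delete $X^+$ from $W_2$ and draw this subgraph along the former path through $u$. Both edges are now matched.

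Assume that $|S|\ge3$, and consider either witness. Among any three vertices of $S$, two lie in a point together with $u$ and $u'$. Otherwise (W3) draws the corresponding $K_{2,3}$ without crossings, and $D^+$ completes a $K_{3,3}$ minor. Also, at most two points containing $u,u'$ meet $S$, since three would form a $K_{3,3}$ minor with $u$, $u'$ and $D^+\cup S$. Call their intersections with $S$ *traces*.

If some $s\in S$ lies in no trace, these two facts imply that $S\setminus\{s\}$ is a trace. In every case, then, $S$ is the union of two cliques, each a trace or a singleton. As the complement of $G[S]$ is connected, these cliques are the classes of its unique bipartition. They are therefore the same in both witnesses. Each class contains one neighbour of $u$ on $C$.

Let $B$ be a class with distinct members $b,b'$. It is the trace of a point $P$ in one witness and of a point $P'$ in the other. We claim that $P=P'$. Suppose that $y\in P\setminus P'$; then $y\in X$.

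In the witness containing $P'$, take a vertex $a$ of the other class and a point $r\supseteq\{a,u\}$ disjoint from $B$. If the other class is a trace, its point will do. Otherwise that class is $\{a\}$, and $a$ has no neighbour in $B$. Now the sets
$$\{b\},\ \{b'\},\ \{u,r\}\qquad\text{and}\qquad\{P'\},\ D^+\cup\{a\},\ \{y\}^+\setminus\{r\}$$
form a $K_{3,3}$ minor. This proves the claim, so the edge of $C$ from $u$ to $B$ is matched.

It remains to treat the case where the other class is a singleton $\{v\}$. In both witnesses, consider each point other than $P$ that meets $X$ and is contained in $P\cup\{v\}$. Delete it if it does not contain $v$. Otherwise replace it by its pairs containing $v$; it misses $B$, because $v$ has no neighbour there.

Delete from $G[X]$ all edges contained in $P$, and let $Y$ be the component of $u$. Let $\widehat Y=Y^+\setminus\{P\}$. Each point of $\widehat Y$ is a pair containing $v$ or has a nation in $X\setminus P$. So all its nations lie in $Y\cup S$. In both witnesses, $\widehat Y$ is connected, and its neighbours are $v$, $P$, and those vertices of $B$ that have a neighbour in $Y\setminus P$.

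At most two of these neighbours lie in $B$, since three would form a $K_{3,3}$ minor with $\widehat Y$, $P$ and $D^+$. Choose distinct $b,b'\in B$ to include them. After contracting $D^+$ into $v$, both witnesses have a cycle $v\,b\,P\,b'$ through all neighbours of $\widehat Y$. By (W4), we can replace $\widehat Y$ in $W_2$ by its version in $W_1$. This matches $uv$ and keeps $P$. ∎

### 3.5 Edges without twins

**Lemma 8.** *Let $uv$ be an edge of $C$ such that neither end has a twin. The two $k$-witnesses can be modified, fixing $D_u\cup D_v$, so that $uv$ is matched.*

*Proof.* Neither $u$ nor $v$ is dominated by another vertex within distance two.

Let $a,b$ alternate with $u,v$ at a point $p$ of either witness, and let $w\notin p$ be adjacent to $a$ and $b$. An $(a,p,b,w)$-cycle has one vertex $x\in\{u,v\}$ inside. By Lemma 3, no point of the other witness contains $x,a,b,w$. In particular:

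> **(∗)** If $a,b$ alternate with $u,v$ at $p$, then every point of the other witness containing $u,v,a,b$ is a subset of $p$.

In each witness choose a point containing $u,v$, and delete all other points contained in it. If $u$ and $v$ now share a face in both witnesses, add the point $\{u,v\}$ to both.

Otherwise let $W$ be a witness in which they share no face, and let $W'$ be the other witness. Let $p$ be the chosen point of $W$, and let $K$ be its set of nations. We may assume that $uv$ is not matched. We shall insert $p$ into $W'$.

**Reduction to one component.** Obtain $G^\circ$ from $G-\{u,v\}$ by deleting the edges contained in $K$. Let $M$ be its component containing $\infty$; thus $D_u\cup D_v\subseteq M$. A point not contained in $K$ meets exactly one component of $G^\circ$, and we say that it *belongs* to that component. In either witness, a component together with its points is connected.

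Let $W_0$ be the subgraph of $W$ induced by $M$, the points belonging to $M$, and $u,v,p$. The rest of $W$ attaches to $W_0$ only at $u,v,p$. None of these three is a cut vertex of $W_0$, since $u$ has a neighbour in $D_v$ and $v$ has a neighbour in $D_u$. So each occurs at most once on any facial walk.

If $u$ and $v$ shared a face of $W_0$, we could follow its boundary from $u$ to $v$ without passing $p$, and they would share a face of $W$. So they share no face of $W_0$. This has two consequences.

- The path $u\,p\,v$ divides $K\cap M$, in the rotation at $p$, into two nonempty sets $K_\ell$ and $K_r$.
- Each component other than $M$, with its points, attaches in $W$ to at most one of $u,v$.

Put $K_0=K_\ell\cup K_r\cup\{u,v\}$. Let $W'_0$ be the subgraph of $W'$ induced by $M$, its points, and $u,v$. It suffices to prove:

> **Claim.** All of $K_0$ lies on one face of $W'_0$.

Given the claim, put $p$ in that face and join it to $K_0$. Then copy each other component, with its points and incidences, from $W$, drawing it alongside the edge $pu$ or $pv$. The result is a $k$-witness that can replace $W'$, and $D_u\cup D_v$ is fixed.

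**The enclosing cycle.** If a point of $W'$ contains $K_0$, then by (∗) it is contained in $K$. It is therefore absent from $W'_0$, and the claim follows. Assume that there is no such point.

Consider the subgraph of $W'$ induced by $K_0$ and the points containing at least two members of $K_0$. It is 2-connected, because a cut vertex would be a point containing $K_0$. Let $\Delta$ be the cycle bounding its outer face.

The cycle $\Delta$ has at most three nations. If it had four, the lifts of the two alternating pairs would meet in a point $q$ containing all four. Take $w\in K_0\setminus q$. Then $q$, $\{w\}^+$ and a new vertex in the outer face would form a $K_{3,3}$ minor with three of those nations.

By Lemma 3, both $u$ and $v$ lie on $\Delta$. So $\Delta$ is either a 4-cycle through $u,v$ or a hexagon $u\,q\,v\,t_v\,b\,t_u$. In the second case we may assume that $b\in K_r$. All other members of $K_0$ are inside $\Delta$.

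Let $M_\Delta$ consist of the vertices of $M$ inside $\Delta$, together with $b$ in the hexagon case. Since $\Delta$ is short, $M_\Delta\subseteq A$.

**Step 1: $G^\circ[M_\Delta]$ has no path from $K_\ell$ to $K_r$.**

Suppose that $\gamma$ is such a path. Its lift in $W$, together with $p$, contains a cycle $\Xi$ separating $u$ from $v$. Let $x\in\{u,v\}$ be inside $\Xi$. Put $t=b$ in the hexagon case, and otherwise let $t$ be the other vertex of $\{u,v\}$.

A $t$-escape of $x$ leaves $\Xi$. So it has a vertex other than $x$ that is equal or adjacent to a vertex of $\gamma$. That vertex of $\gamma$ is not $t$, and hence is inside $\Delta$.

Let $z$ be the last vertex of the escape that is inside $\Delta$ or has a neighbour inside $\Delta$. Then $z\ne x$, and $z$ is outside $\Delta$. By (W1), it lies in a point of $\Delta$, which cannot contain $t$. Thus $\Delta$ is a hexagon, and $q$ is its only point containing $z$.

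Let $\zeta$ be the part of the escape from $z$ to $\infty$. No vertex of $\zeta-z$ is equal or adjacent to a vertex of $\gamma$, so $z$ is outside $\Xi$. As $x,z\in q$ are adjacent, they share a point $r$ of $\Xi$. They alternate at $r$ with its two neighbours $c,c'$ on $\Xi$. The nations $c,c'$ are adjacent to $z$, so they are inside $\Delta$ and lie in $q$.

Suppose that $w\in q\setminus r$. A $(c,r,c',w)$-cycle of $W$ separates $x$ from $z$. Each of its points contains $c$ or $c'$, so $\zeta$ neither meets nor crosses it. Hence $x$ is inside this cycle, although $x,c,c',w\in q$. This contradicts Lemma 3, so $q\subseteq r$.

Since $c,z$ alternate with $u,v$ at $q$, (∗) gives $r\subseteq q$. Thus $uv$ is matched, contrary to our assumption.

**Step 2: in the hexagon case, if $y\in\{u,v\}$ and $t_y$ meets $K_\ell$, then $t_y\subseteq K$.**

Suppose that $a\in t_y\cap K_\ell$ and $w\in t_y\setminus K$. An $(a,p,b,w)$-cycle $\Theta$ of $W$ has some $x\in\{u,v\}$ inside. By Lemma 3, $x\neq y$.

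A $w$-escape of $x$ avoids $a,b,y$ and can leave $\Theta$ only through $p$. Let $c$ be its last vertex in $K$. Then $c\in K_0\setminus\{u,v,b\}$, so $c$ is inside $\Delta$.

The vertices after $c$ are outside $\Theta$ and lie in none of its points. They are therefore adjacent to neither $x$ nor $w$. But every point of $\Delta$ contains $x$ or $w$, so the escape cannot leave $\Delta$. This is a contradiction.

**Step 3: finding the face.**

Call a component of $G^\circ[M_\Delta]$ *left* if it meets $K_\ell$, and *right* if it meets $K_r$. By Step 1, no component is both. Let $L$ consist of the left components and all points of $W'_0$ that meet them.

No point $r$ of $L$ contains a vertex $c'\in M_\Delta\setminus L$. Otherwise, take $c\in r$ in a left component. Since $cc'$ is not an edge of $G^\circ$, we have $c\in K_\ell$ and $c'\in K_r$. A vertex of $r\setminus K$ is adjacent to both in $G^\circ$, so it is outside $\Delta$. Hence $r$ lies on $\Delta$. This contradicts (∗) if $r$ contains $u,v$, and Step 2 otherwise.

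Every component of $G^\circ[M_\Delta]$ that lies entirely inside $\Delta$ is joined to $\infty$ in $G^\circ$. It therefore meets a point of $\Delta$ belonging to $W'_0$. For a left component this point is in $L$, and for a right component it is not.

It follows that exactly one point of $\Delta$ is in $L$. In the hexagon case this is $q$, since $t_u$ and $t_v$ contain $b$. In the 4-cycle case, call it $q$.

Let $J$ consist of $\Delta$ and the part of $W'_0$ inside $\Delta$. We have shown that $L$ is a component of $J-\{u,v\}$. Another component contains $\Delta-\{u,q,v\}$ and all right components. So there is a curve from $u$ to $v$ inside $\Delta$, internally disjoint from $J$, that separates $K_\ell$ from $K_r$ in the closed disc bounded by $\Delta$. It runs in a face $f$ of $W'_0$.

For any $a\in K_\ell$ and $c\in K_r$, a lift $a\,r\,c$ in $W'$ lies in this disc and crosses the curve. Hence $r\notin W'_0$, and the lift runs in $f$. So $a$ and $c$ are incident with $f$, as are $u$ and $v$. This proves the claim. ∎

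### 3.6 Proof of Theorem 2

Apply Lemma 7 to each vertex of $C$ that has a twin, and Lemma 8 to each remaining edge.

At every step, each edge of $C$ that is not being treated has an end in the fixed set, by Lemma 5(3). So matched edges stay matched. Also, the drawn lift of $P_u$ is unchanged and avoids both the old and the new lifts of the treated edges. So $C$ stays essential in $W_2$.

Since $C$ is induced, distinct edges of $C$ lie in distinct points. We thus obtain a lift $\Gamma$ of $C$ that is a cycle of both witnesses and separates $B_I$ from $B_O$ in $W_2$. Colour the nations on the $B_I$ side of $\Gamma$ in $W_2$ *red*. Colour all other nations off $C$, including those of $O$, *blue*.

Call an edge of $G$ *loose* if it lies in no point of $\Gamma$. A loose edge has at most one end on $C$ and cannot join a red nation to a blue one. So it has a well-defined colour.

**Claim.** *No clique contains a red loose edge and a blue loose edge that are disjoint.*

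Suppose that $aa'$ and $bb'$ are such edges, with $a$ red and $b$ blue. Consider any three of these four vertices that include a red and a blue nation. Those two share a point $p$ of $\Gamma$. The third is not in $p$, since it forms a loose edge with one of them.

In a suitable standard drawing from $W_2$, this triangle crosses the edge of $C$ in $p$ exactly once. It therefore has a vertex of $C$ inside. By Lemma 4, at least two vertices of every such triple lie in $R$. There are three cases up to symmetry.

- *Both $a'$ and $b'$ lie on $C$.* The point of $\Gamma$ containing $a,b$ contains neither of them. So $a$ and $b$ each have four neighbours on $C$. By Lemma 5(1), neither is in $R$, a contradiction.
- *Only $a'$ lies on $C$.* The pairs $ab$ and $ab'$ lie in distinct points of $\Gamma$, and neither point contains $a'$. So $a$ has four neighbours on $C$. Hence $a\notin R$, and $b,b'\in R$. By Lemma 5(1), there are consecutive vertices $v_1,v_2,a',v_4,v_5$ of $C$ such that the two points contain $v_1v_2$ and $v_4v_5$. The edge $bb'$ contradicts Lemma 5(2).
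- *Neither lies on $C$.* The pairs $ab$, $ba'$, $a'b'$, $b'a$ lie in four distinct points of $\Gamma$. At least three of the four vertices are in $R$, say $b,a',b'$. By Lemma 5(1), the four points are consecutive in the listed order. Again $bb'$ contradicts Lemma 5(2).

This proves the claim.

Consider a point $q$ of $W_1$ not on $\Gamma$. Remove from it every nation that lies in no loose edge within $q$. If $q$ contains loose edges of both colours, then by the claim all its loose edges share one vertex of $C$. In that case replace $q$ by these edges, regarded as points of size two. We still have a $k$-witness, and no point off $\Gamma$ contains nations of both colours.

Let $\widehat Y$ be the component of $W_1-\Gamma$ containing $B_I$. Let $Y$ be its set of nations, all of which are red, and let $T\subseteq V(\Gamma)$ be its neighbourhood.

From $W_2$ take the nations $Y\cup I$, their incidences with points of $\Gamma$, and the other points that meet them, restricted to the nations in $Y\cup I\cup T$. This graph is drawn in a disc bounded by $\Gamma$ and meets $\Gamma$ only in $T$. By (W4), it can replace $\widehat Y$ in $W_1$.

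All points of the result are cliques of size at most $k$. A loose edge with an end in $Y\cup I$ has its other end in $Y\cup I\cup T$, so it is covered by the inserted part. Every other edge is covered by a retained point of $W_1$. Thus we have a $k$-witness of $G$.

Finally, the construction takes polynomial time. Finding a shortest essential cycle is a shortest odd cycle problem in a graph with $\mathbb Z_2$-labelled edges. Lemmas 6–8 are used at most $n$ times each. Their constructions require only component computations and explicit changes to plane graphs. ∎

## 4. The algorithm

The treewidth of a witness is that of its incidence graph. It can be bounded even when $G$ has large cliques.

### 4.1 Adding a vertex

Monadic second-order logic (MSO) was applied to map graphs of bounded treewidth in [1]. We need a version that assumes bounded treewidth only for a witness.

**Lemma 9.** *Fix $t$. Suppose we are given $N(v)$ and a $k$-witness $W$ of $G-v$ of size $O(n)$ and treewidth at most $t$. We can find a $k$-witness of $G$ with distinct points of size at least two, or decide that $G$ has no $k$-witness, in time $k^{O(1)}n$. For $k=\infty$ the time is $O(n)$.*

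*Proof.* Compute a tree decomposition of $W$ of width at most $t$ over a subcubic tree $\mathcal T$ with $O(n)$ nodes [9]. Add $v$ to every bag. Each nation and each point then occupies a subtree of $\mathcal T$.

We first show that if $G$ has a $k$-witness, then it has one, $W^*$, with a tree decomposition of bounded width over the same tree, in which each nation's subtree contains its old subtree.

Choose $W^*$ with no points of size less than two and with $\sum_q\binom{|q|}{2}$ minimum. A pair in a point is *private* if it lies in no other point. By minimality, each nation of a point $q$ is in a private pair of $q$. Moreover, if $|q|\ge3$, the private pairs do not all share one nation, since otherwise they could replace $q$.

Apply (W5) in $W^*$ to each point $K$ of $W$. Add the special nations of $K$ to every bag containing $K$. This gives the new subtrees of the nations, and the bags remain bounded.

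Give each point of $W^*$ a minimal subtree meeting the subtrees of all its nations. The points whose subtree is a single given node are distinct subsets of its bag, so their number is bounded. It remains to bound the number of points whose subtree contains a given edge $e$ of $\mathcal T$.

Call a nation a *boundary* nation if its subtree contains $e$. Otherwise call it *left* or *right*, according to its side of $e$. Each point to be counted contains a left and a right nation.

Adjacent left and right nations share a point of $W$ whose subtree contains $e$, and neither is special for that point. Hence a bounded family $\mathcal P$ of points of $W^*$ covers all left–right edges. Discard from the count the members of $\mathcal P$, and the boundedly many points with a private pair of boundary nations.

In a remaining point $q$, each private pair contains a left nation or a right nation, but not both, and both kinds occur. If every pair of the first kind met every pair of the second, all private pairs would share one boundary nation. So there are disjoint private pairs $aa'$ and $bb'$ with $a$ left and $b$ right.

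The pair $ab$ lies in some $P_1\in\mathcal P$. Either $a'$ is a boundary nation or $a'b$ lies in some $P_2\in\mathcal P$. Likewise, either $b'$ is a boundary nation or $ab'$ lies in some $P_3\in\mathcal P$. By privacy, the $P_i$ are distinct. So $q$ has three internally disjoint paths of length at most two, through $a$, $a'$ and $b'$, to distinct vertices of a bounded set.

Suppose that there were sufficiently many such points $q$. By the pigeonhole principle and the sunflower lemma, we could find three with the same path ends, such that each middle vertex is either used by only one of them or used by all three in the same role. Truncating the paths at the common middle vertices gives a subdivision of $K_{3,3}$. This proves the bound.

Colour the subtrees with a bounded number of colours so that intersecting subtrees have different colours. Then $W^*$ is described by a labelling of $\mathcal T$ over a fixed alphabet. The labels record the subtrees, the correspondence with the old nations, and each incidence at exactly one node.

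The following conditions on a labelling are MSO-definable: the incidence graph is planar, its points are distinct and have size at least two, and it defines the same adjacencies as $W$ and $N(v)$. They are therefore checked by a fixed tree automaton, and an accepted labelling can be found in $O(n)$ time [2].

For finite $k$, add one counter with values at most $k$ per colour, to count the incidences of the current point of that colour. The automaton then has $k^{O(1)}$ states. ∎

### 4.2 Deleting vertices

A planar graph of treewidth greater than $6g$ has a $g\times g$ grid minor [13]. Put $g=1700$ and $t=6g$.

**Lemma 10.** *Let $V(G)$ be partitioned into $F$ and $U$. Suppose that $U$ is empty, or that all of $U$ is within distance two of a connected set $U_0\subseteq U$ that is a single vertex or has no neighbour in $F$. Suppose we are given $N(U)$ and a $k$-witness $W$ of $G[F]$ of size $O(n)$ and treewidth greater than $t$. In $O(n)$ time we can either conclude that $G$ is not a map graph, or find a nonempty $I\subseteq F$ such that $G$ is a $k$-map graph if and only if $G-I$ is.*

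*Proof.* In linear time we can find a subgraph of $W$ of treewidth greater than $t$, with a tree decomposition of width at most $2t$ [9]. We can then find a $g\times g$ grid minor in it in linear time [2]. Extend the branch sets to a partition of their component of $W$ into connected *cells*, indexed by grid positions.

The grid has a unique embedding in the sphere. So a cell not on its boundary is adjacent only to cells at $\ell_\infty$-distance one. Away from the boundary, adjacent nations are therefore at $\ell_\infty$-distance at most two. Also, the nations in any connected set of at least two cells form a nonempty connected set of $G$.

For $1\le i,j\le20$, let the *zone* with centre $(80i,80j)$ consist of the nations at $\ell_\infty$-distance at most 34 from that position.

*Case 1: every zone has a neighbour in $U$.* We show that $G$ has no witness.

Distinct zones are nonadjacent. Join each two horizontally or vertically consecutive zones by a path of $G$, using the cells on the segment between their centres that are at distance at least 33 from both centres. These paths are nonadjacent to one another and to the other zones.

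In any witness of $G$, the sets $Y^+$ for the zones $Y$, together with lifts of these paths, therefore form a $20\times20$ grid minor. Contract this model to a grid. If $U_0$ has no neighbour in $F$, also contract $U_0^+$, which is disjoint from the model.

All grid vertices are now within distance six of one vertex. The grid has treewidth 20, whereas a planar graph of radius $r$ has treewidth at most $3r+1$ [11]. This is a contradiction.

*Case 2: some zone has no neighbour in $U$.* Let $\rho$ be the $\ell_\infty$-distance from its centre, and define sets of nations by
$$I=\{\rho\le1\},\quad A=\{2\le\rho\le34\},\quad B_I=\{2\le\rho\le3\},\quad B_O=\{33\le\rho\le34\}.$$
Let $O$ be the rest of the component of $G$ containing the zone. Then $N(I)\subseteq B_I$ and $N(O)\subseteq B_O$. Let $W_2$ be the restriction of $W$ to $I\cup A$.

The ring of cells with $\rho=18$ contains a cycle of $W_2$ separating $B_I$ from $B_O$. Let $C_0$ be the corresponding cycle of $G$.

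For a central vertex $w$, the ball $N^4[w]$ lies in a square of cells contained in $\{4\le\rho\le32\}$. This square misses $B_I\cup B_O$ and at least one of the two horizontal rays from the centre. That ray supplies $P_w$.

By Theorem 2, any $k$-witness of $G-I$ yields one of $G$. The converse holds by restriction. ∎

### 4.3 Proof of Theorem 1

We may assume that the input graph is connected. Fix a root, and process the vertices in order of non-increasing distance from it. Let $U$ be the set of unprocessed vertices. We maintain a set $F$ of processed vertices and a $k$-witness $W$ of $G[F]$, such that

> $G$ is a $k$-map graph if and only if $G[F\cup U]$ is.

Initially $F$ is empty. Before each round, $W$ has treewidth at most $t$. A round has two steps.

1. Move the next vertex from $U$ to $F$, and update $W$ by Lemma 9. Reject if there is no witness.
2. While $W$ has treewidth greater than $t$, apply Lemma 10 to $G[F\cup U]$. Either reject, or delete the returned set $I$ from $F$ and from $W$.

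Accept after the last round.

The hypothesis of Lemma 10 always holds. If $U\neq\emptyset$, let $d$ be the largest distance from the root to a vertex of $U$. For $d\ge2$, take $U_0$ to be the ball of radius $d-2$ around the root. Otherwise take the root itself. Shortest paths from $U$ to the root stay in $U$, so deletions do not affect them.

Correctness follows from Lemmas 9 and 10. There are at most $n$ insertions and at most $n$ deletions. The witness always has size $O(n)$, and maintaining $N(U)$ by counters takes $O(n^2)$ time in total. The running time is therefore $O(n^2)$ for $k=\infty$, and $k^{O(1)}n^2$ for finite $k$.

To construct a map, start from the final witness and undo the deletions in reverse order using Theorem 2. After each step, discard repeated points and points of size less than two. This takes polynomial time. ∎

## References

1. P. Angelini, M. A. Bekos, G. Da Lozzo, M. Gronemann, F. Montecchiani, A. Tappini. Recognizing map graphs of bounded treewidth. *Algorithmica* 86 (2024). arXiv:2206.14898.
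2. S. Arnborg, J. Lagergren, D. Seese. Easy problems for tree-decomposable graphs. *J. Algorithms* 12 (1991).
3. F. J. Brandenburg. Recognizing optimal 1-planar graphs in linear time. *Algorithmica* 80 (2018). arXiv:1602.08022.
4. F. J. Brandenburg. Characterizing and recognizing 4-map graphs. *Algorithmica* 81 (2019).
5. Z.-Z. Chen, M. Grigni, C. H. Papadimitriou. Map graphs. *J. ACM* 49 (2002). arXiv:cs/9910013.
6. Z.-Z. Chen, M. Grigni, C. H. Papadimitriou. Recognizing hole-free 4-map graphs in cubic time. *Algorithmica* 45 (2006).
7. F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh, M. Zehavi. Decomposition of map graphs with applications. *Discrete Comput. Geom.* (2026). arXiv:1903.01291.
8. H. Förster, M. Kaufmann, C. N. Raftopoulou. Recognizing and embedding simple optimal 2-planar graphs. *Graph Drawing* 2021. arXiv:2108.00665.
9. L. Perković, B. Reed. An improved algorithm for finding tree decompositions of small width. *Int. J. Found. Comput. Sci.* 11 (2000).
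10. B. Reed, K. Smith, A. Vetta. Finding odd cycle transversals. *Oper. Res. Lett.* 32 (2004).
11. N. Robertson, P. D. Seymour. Graph minors III: Planar tree-width. *J. Combin. Theory Ser. B* 36 (1984).
12. N. Robertson, P. D. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory Ser. B* 63 (1995).
13. N. Robertson, P. D. Seymour, R. Thomas. Quickly excluding a planar graph. *J. Combin. Theory Ser. B* 62 (1994).
14. M. Thorup. Map graphs in polynomial time. *FOCS* 1998.
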